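\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\con}{\mathfrak c}
\newcommand{\cF}{\mathcal F}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Renormings and Lipschitz isomorphisms]{Three problems of Godefroy, Lancien and Zizler on renormings and Lipschitz isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Lipschitz isomorphisms between Banach spaces preserve neither the existence of a Fr\'echet smooth norm nor that of a locally uniformly rotund (LUR) norm. This answers questions of Godefroy, Lancien and Zizler. We give scattered compacta $K$ and $L$ such that $C(K)$ and $C(L)$ are Lipschitz isomorphic, $C(K)$ has an LUR norm and a $C^\infty$ norm, and no equivalent norm on $C(L)$ is Fr\'echet smooth, strictly convex or Kadec. The two spaces are twisted sums of $c_0(\con)$ and the same tree space, and they are compared by means of a diagonal principle. We also prove that every Lipschitz-free space has an LUR renorming, so that every Banach space is a Lipschitz direct factor of an LUR space.
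\end{abstract}

\maketitle

\section{Introduction}

Godefroy, Lancien and Zizler tabulate in \cite{GLZ} the properties of Banach spaces that survive a nonlinear change of variables. Lipschitz isomorphisms preserve reflexivity, the Radon--Nikod\'ym property, the Asplund property and the existence of an asymptotically uniformly smooth norm. They do not preserve the existence of a uniformly G\^ateaux smooth norm. For two of the central classes of renorming theory, Tables 4 and 5 of \cite{GLZ} contain question marks, and we know of no later answer. We number these questions as follows.

\begin{itemize}
\item \textbf{Problem 1} Is the existence of an equivalent Fr\'echet smooth norm preserved by Lipschitz isomorphisms?
\item \textbf{Problem 2} Is the existence of an equivalent LUR norm preserved by Lipschitz isomorphisms, or by uniform homeomorphisms?
\item \textbf{Problem 3} If $X$ admits a Lipschitz, or coarse Lipschitz, embedding into an LUR space, does $X$ have an equivalent LUR norm?
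\end{itemize}

All the answers are negative, and no additional set-theoretic axioms are needed.

\begin{theorem}\label{main}$\;$
\begin{enumerate}[(a)]
\item There are scattered compacta $K$ and $L$ such that $C(K)$ and $C(L)$ are Lipschitz isomorphic, $C(K)$ has an equivalent LUR norm and an equivalent $C^\infty$ norm, and no equivalent norm on $C(L)$ is Fr\'echet smooth, strictly convex or Kadec.
\item The Lipschitz-free space over any metric space has an equivalent LUR norm. Consequently, for every Banach space $X$ there is a Banach space $Y$ such that $X\oplus Y$ is Lipschitz isomorphic to an LUR space.
\item The Lipschitz class of the spaces in (a) contains $2^\con$ pairwise nonisomorphic spaces with the renorming properties of $C(K)$, and $2^\con$ with those of $C(L)$.
\end{enumerate}
\end{theorem}

Part (a) settles the three problems at once, within the class of Asplund $C(K)$-spaces. Part (b) shows that LUR renormability puts no restriction at all on the metric spaces that a Banach space may contain.

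Any counterexample has to be nonseparable. Separable spaces always have LUR norms, and they have Fr\'echet smooth norms exactly when they are Asplund \cite{DGZ}. Thus the recent examples of separable spaces that are Lipschitz isomorphic but not isomorphic \cite{OAI,Ta} do not bear on these problems. In the nonseparable setting, Aharoni and Lindenstrauss \cite{AL} found a space that is Lipschitz isomorphic to $c_0(\con)$ and is not weakly compactly generated. Deville, Godefroy and Zizler \cite{DGZ90} then showed that $C(K)$ is Lipschitz isomorphic to some $c_0(\Gamma)$ whenever $K$ has finite height. All these spaces, however, have LUR norms and Fr\'echet smooth norms \cite{DGZ}.

Our proof of (a) resembles an argument in the paper \cite{CCMPS} by Cabello S\'anchez, Castillo, Marciszewski, Plebanek and Salguero-Alarc\'on. They add isolated points to one compact space in two different ways and obtain two twisted sums with the same quotient. Under Martin's axiom each quotient map lifts through the other. The diagonal principle of \cite{CM} and the absorption of the kernel then show that the two spaces are isomorphic. We compare two discrete extensions of one tree, with Lipschitz liftings in place of linear ones. The liftings are given by a formula modelled on that of \cite{AL}. Part (c) uses the counting argument of \cite[Section 5]{CCMPS}.

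The trees themselves owe much to Haydon \cite{H99}. By inserting nodes into a tree similar to ours, he proved that strictly convex renormability is not a three-space property and that Fr\'echet smooth renormability does not pass to quotients. The renorming properties of our trees can also be deduced from his characterizations, although we include direct proofs. The new point in (a) is that inserting these nodes does not change the Lipschitz class of the function space.

Sections 2--4 contain the tools. Parts (a), (b) and (c) of Theorem \ref{main} are proved in Sections 5, 6 and 7, respectively.

\section{Preliminaries on twisted sums and Lipschitz maps}

All Banach spaces are real. We write $X\simeq Y$ if $X$ and $Y$ are linearly isomorphic. We write $X\sim Y$ if they are \emph{Lipschitz isomorphic}, that is, if there is a Lipschitz bijection $X\to Y$ with Lipschitz inverse.

A \emph{twisted sum} of $Y$ and $X$ is the middle space of an exact sequence $0\to Y\to Z\to X\to 0$. We regard $Y$ as the kernel of the quotient map. A \emph{Lipschitz section} is a Lipschitz right inverse of that map. The following is the Lipschitz form of the diagonal principle; compare \cite[Proposition 2.1(2)]{CCMPS}.

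\begin{prop}\label{diag}
Consider two exact sequences
$$\begin{CD}
0@>>> Y @>>> Z @>\rho>> X@>>>0\\
&&&&&&@|\\
0@>>> Y' @>>> Z' @>>\rho'> X@>>>0
\end{CD}$$
If there are Lipschitz maps $u:Z\to Z'$ and $v:Z'\to Z$ with $\rho'u=\rho$ and $\rho v=\rho'$, then $Y'\oplus Z\sim Y\oplus Z'$. This is the case when both sequences have Lipschitz sections.
\end{prop}

\begin{proof}
Let $P=\{(z,z')\in Z\oplus Z':\rho z=\rho'z'\}$ be the pull-back space. The map $(z,z')\mapsto(z'-u(z),z)$ is a Lipschitz isomorphism of $P$ onto $Y'\oplus Z$, with inverse $(y',z)\mapsto(z,y'+u(z))$. Symmetrically, $P\sim Y\oplus Z'$. Given sections $\sigma$ and $\sigma'$, take $u=\sigma'\rho$ and $v=\sigma\rho'$.
\end{proof}

Taking $Y'=0$ and $Z'=X$, we recover the observation of \cite{AL} that a Lipschitz section gives $Z\sim Y\oplus X$.

\section{Preliminaries on renormings}

A norm is \emph{LUR} if $\|x_n\|=\|x\|=1$ and $\|x+x_n\|\to2$ imply $\|x_n-x\|\to0$. It is \emph{Kadec} if the weak and norm topologies agree on its unit sphere. LUR norms are strictly convex and Kadec. Smoothness of a norm always means smoothness away from the origin.

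The next lemma is a variation on the methods of Troyanski \cite{Tr} and Zizler \cite{Zi}, and it belongs to the circle of transfer results in \cite{MOTV}. We give a proof because we need it for seminorms that do not come from linear functionals.

\begin{lemma}\label{lur}
Let $(p_\gamma)_{\gamma\in\Gamma}$ be seminorms on a Banach space $X$ with $p_\gamma\le\|\cdot\|$, and let $(X_\gamma)_{\gamma\in\Gamma}$ be separable subspaces of $X$. Suppose that, for every $x\in X$,
\begin{enumerate}[(i)]
\item $(p_\gamma(x))_{\gamma\in\Gamma}\in c_0(\Gamma)$;
\item $x$ lies in the closed span of the spaces $X_\gamma$ with $p_\gamma(x)\ne0$.
\end{enumerate}
Then $X$ has an equivalent LUR norm.
\end{lemma}

\begin{proof}
We may assume that $\Gamma$ is infinite. For finite $B\subseteq\Gamma$ put $P_B=\sum_{\gamma\in B}p_\gamma$, fix a dense sequence $(z_{B,j})_j$ in $\sum_{\gamma\in B}X_\gamma$, and put $d_{B,j}(x)=\dist(x,\R z_{B,j})$. Consider the countably many bounded seminorms
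\[
N_{m,j,\lambda}=\sup_{|B|=m}\,(P_B+\lambda d_{B,j}),\qquad m,j\ge1,\quad \lambda\in\{0,1,\tfrac12,\tfrac13,\dots\}.
\]
Choose positive weights so small that $\|x\|_1^2=\|x\|^2+\sum w_{m,j,\lambda}N_{m,j,\lambda}(x)^2$ defines an equivalent norm.

Suppose that $\|x_n\|_1=\|x\|_1=1$ and $\|x+x_n\|_1\to2$. For every seminorm $N$ we have
\[
2N(x)^2+2N(x_n)^2-N(x+x_n)^2\ge(N(x)-N(x_n))^2 .
\]
Hence $N(x_n)\to N(x)$ and $N(x+x_n)\to2N(x)$ for $N=\|\cdot\|$ and for each $N=N_{m,j,\lambda}$.

Let $0<\varepsilon<\|x\|/2$. By (i) and (ii), there are a finite set $A=\{\gamma:p_\gamma(x)\ge\tau\}$, where $\tau>0$, and an index $j$ such that $z=z_{A,j}$ satisfies $\|x-z\|<\varepsilon$. Put $m=|A|$. By (i) there is $b>0$ such that $P_B(x)\le P_A(x)-b$ whenever $|B|=m$ and $B\ne A$.

Take $\lambda$ with $\lambda\|x\|\le b/2$, and write $N=N_{m,j,\lambda}$ and $N_B=P_B+\lambda d_{B,j}$. Then $N(x)=N_A(x)$, and $N_B(x)\le N(x)-b/2$ for the other sets $B$ of size $m$. Choose sets $B_n$ of size $m$ with $N_{B_n}(x+x_n)\to2N(x)$. By the triangle inequality, both $N_{B_n}(x)$ and $N_{B_n}(x_n)$ tend to $N(x)$. So $B_n=A$ eventually, and $N_A(x_n)\to N_A(x)$. Using this once with $\lambda=0$ and once with $\lambda>0$, we obtain
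\[
d_{A,j}(x_n)\to d_{A,j}(x)<\varepsilon .
\]
Thus, for large $n$, there are scalars $a_n$ with $\|x_n-a_nz\|<\varepsilon$ and $|a_n|\le4$, and so $\|x_n-a_nx\|\le5\varepsilon$.

It follows that $\dist(x_n,\R x)\to0$. Since $\|x_n\|\to\|x\|$ and $\|x+x_n\|\to2\|x\|$, we conclude that $x_n\to x$.
\end{proof}

For smooth norms we use Haydon's theorem on Talagrand operators.

\begin{theorem}[\cite{H96}]\label{tal}
Let $L$ be locally compact and let $S:C_0(L)\to c_0(L\times\{0,1\})$ be a bounded linear operator. Suppose that for every $f\neq0$ there is $(y,i)$ with $|f(y)|=\|f\|_\infty$ and $Sf(y,i)\ne0$. Then $C_0(L)$ has an equivalent $C^\infty$ norm.
\end{theorem}

\begin{corollary}\label{both}
Let $L$ be locally compact, and let each $y\in L$ be assigned a countable compact open neighborhood $U_y$. Let $S:C_0(L)\to c_0(L\times\{0,1\})$ be a bounded linear operator with the following property: whenever $f(x)\ne0$, there is $(y,i)$ such that
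\[
x\in U_y,\qquad |f(y)|\ge|f(x)|,\qquad Sf(y,i)\ne0 .
\]
Then $C_0(L)$ has an equivalent $C^\infty$ norm and an equivalent LUR norm.
\end{corollary}

\begin{proof}
Taking $x$ with $|f(x)|=\|f\|_\infty$, we see that Theorem \ref{tal} applies.

For the LUR norm, assume $\|S\|\le1$ and apply Lemma \ref{lur} with $p_{y,i}(f)=|Sf(y,i)|$ and $X_{y,i}=C(U_y)$. A function $f$ vanishes outside the union $U$ of those $U_y$ for which some $p_{y,i}(f)$ is nonzero. Hence it is a uniform limit of functions with compact support in $U$. Each of these is a finite sum of members of the corresponding spaces $C(U_y)$, so condition (ii) holds.
\end{proof}

\section{Preliminaries on trees}

By a \emph{tree} we mean a partially ordered set $T$ with a least element $0$, in which every interval $[0,x]$ is well ordered and any two nodes $x,y$ have a greatest lower bound $x\wedge y$. Its topology is generated by the sets $[0,x]$ and their complements. The space $T$ is locally compact and scattered, each $[0,x]$ is compact and open, and nodes with an immediate predecessor are isolated. By the Stone--Weierstrass theorem, the functions $\chi_{[0,x]}$ span a dense subspace of $C_0(T)$. We shall often use that a bounded, disjointly supported sequence in $C_0(T)$ is weakly null.

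\subsection{Kurepa's tree} Let $Q=\mathbb Q\cap(0,1)$. Let $\Lambda$ be the set of all well-ordered sets $t\subseteq Q$ with $\sup t<1$, where $\sup\emptyset=0$. We put $s\le t$ if $s$ is an initial segment of $t$. Then $\Lambda$ is a tree of cardinality $\con$. The immediate successors of $t$ are the sets $t\cup\{q\}$, where $q\in Q$ exceeds all elements of $t$.

\subsection{Its discrete extensions} Given any function $k:Q\to\omega$, let $T_k$ be the set $\Lambda\times\omega$ with the order
\[
(s,m)\le(t,n)\iff
\begin{cases}
s=t\ \text{ and }\ m\le n,\quad\text{or}\\
s<t\ \text{ and }\ m\le k(\min(t\setminus s)).
\end{cases}
\]
In other words, we grow a spine $(t,0)<(t,1)<\dots$ from each $t$, and we attach the successor $t\cup\{q\}$ to the node $(t,k(q))$ of this spine. Then $T_k$ is a tree in which every $[0,x]$ is countable.

We identify $t\in\Lambda$ with $(t,0)$. The set $D=T_k\setminus\Lambda$ consists of $\con$ isolated points. The trace of $[0,(t,n)]$ on $\Lambda$ is the interval $[0,t]$ of $\Lambda$. Hence $\Lambda$ is a closed subspace of $T_k$ carrying its own tree topology, and restriction gives an exact sequence
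\begin{equation}\label{seq}
\begin{CD}0@>>> c_0(\con)@>>> C_0(T_k)@>R_k>> C_0(\Lambda)@>>>0.\end{CD}
\end{equation}

The nodes $(t,1)$, with $t$ of order type $\omega$, form an antichain of $\con$ isolated points. An antichain meets each $[0,x]$ at most once, so this set is clopen and discrete. Therefore $c_0(\con)$ is complemented in $C_0(T_k)$, and
\begin{equation}\label{absorb}
C_0(T_k)\simeq c_0(\con)\oplus C_0(T_k).
\end{equation}
In particular, $C_0(T_k)$ is isomorphic to the space of all continuous functions on the one-point compactification of $T_k$.

\section{Solution to Problems 1, 2 and 3}

We first show that the Lipschitz class of $C_0(T_k)$ does not depend on $k$.

\begin{lemma}\label{section}
For every $k$, the sequence \eqref{seq} has a Lipschitz section.
\end{lemma}

\begin{proof}
For $(t,n)\in D$, let $H(t,n)$ be the set of immediate successors $t\cup\{q\}$ of $t$ in $\Lambda$ with $k(q)\ge n$. Given $f\in C_0(\Lambda)$, put $\sigma f=f$ on $\Lambda$ and
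\[
\sigma f(t,n)=\sup_{u\in H(t,n)}f^+(u)-\sup_{u\in H(t,n)}f^-(u)\qquad\text{for }(t,n)\in D,
\]
where an empty supremum is $0$. Then $\sigma:C_0(\Lambda)\to\ell_\infty(T_k)$ is $2$-Lipschitz. We have to check that $\sigma f\in C_0(T_k)$. By continuity of $\sigma$, it suffices to do so for a finite sum $f=\sum_ia_i\chi_{[0,t_i]}$.

Let $g\in C_0(T_k)$ be the same sum, with the intervals $[0,t_i]$ now taken in $T_k$. Then $g=f$ on $\Lambda$. For $n\ge1$, we have $(t,n)\le t_i$ if and only if $u\le t_i$ for some $u\in H(t,n)$, and this $u$ is unique. Therefore
\[
g(t,n)=\sum_{u\in H(t,n)}f(u).
\]
This equals $\sigma f(t,n)$ unless $f$ is nonzero at two distinct points of $H(t,n)$. In that case there are $i,j$ such that $t=t_i\wedge t_j<t_i$ and $n\le k(\min(t_i\setminus t))$. Only finitely many pairs $(t,n)$ satisfy these conditions. So $\sigma f-g$ is supported on a finite set of isolated points, and $\sigma f\in C_0(T_k)$.
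\end{proof}

\begin{theorem}\label{same}
$C_0(T_k)\sim C_0(T_l)$ for all $k,l:Q\to\omega$.
\end{theorem}

\begin{proof}
By Lemma \ref{section}, Proposition \ref{diag} applies to the diagram
$$\begin{CD}
0@>>> c_0(\con) @>>> C_0(T_k) @>R_k>> C_0(\Lambda)@>>>0\\
&&&&&&@|\\
0@>>> c_0(\con) @>>> C_0(T_l) @>>R_l> C_0(\Lambda)@>>>0
\end{CD}$$
Together with \eqref{absorb}, this gives
\[
C_0(T_k)\simeq c_0(\con)\oplus C_0(T_k)\sim c_0(\con)\oplus C_0(T_l)\simeq C_0(T_l).\qedhere
\]
\end{proof}

The available norms, on the other hand, depend strongly on $k$.

\begin{prop}\label{good}
If $k$ is injective, then $T_k$ satisfies the hypotheses of Corollary \ref{both}. Hence $C_0(T_k)$ has an equivalent LUR norm and an equivalent $C^\infty$ norm.
\end{prop}

\begin{proof}
A node $x=(t,n)$ has the immediate successor $x'=(t,n+1)$ and at most one other, namely $x''=t\cup\{q\}$ with $k(q)=n$. Put $U_x=[0,x]$ and
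\[
Sf(x,0)=f(x)-f(x')-f(x''),\qquad Sf(x,1)=2^{-n}f(x''),
\]
where $f(x'')$ is read as $0$ if $x''$ does not exist. This defines a bounded operator into $\ell_\infty(T_k\times\{0,1\})$.

Let $f=\chi_{[0,v]}$, where $v=(s,m)$. Then $Sf(\cdot,0)=\chi_{\{v\}}$. Moreover, $Sf(x,1)\ne0$ only if $x=(s\cap(0,q),k(q))$ for some $q\in s$, and then $Sf(x,1)=2^{-k(q)}$. Since $k$ is injective, $Sf\in c_0(T_k\times\{0,1\})$. By density, the same holds for all $f\in C_0(T_k)$.

Suppose now that $f(x)\ne0$. The set $\{y\ge x:|f(y)|\ge|f(x)|\}$ is compact. It is covered by finitely many intervals $[0,v]$, and so it has a maximal element $y$. If $Sf(y,0)=Sf(y,1)=0$, then $f(y')=f(y)$, contradicting maximality. Thus $y$ is as required.
\end{proof}

The next proof combines Haydon's function $\mu$ from \cite{H99} with the shrinking of cones that goes back to Kurepa's proof that $\Lambda$ is not special. All three failures are found at a single point.

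\begin{prop}\label{bad}
Suppose that $l^{-1}(0)$ and $l^{-1}(1)$ are both dense in $Q$. Then no equivalent norm on $C_0(T_l)$ is strictly convex, Kadec or Fr\'echet smooth.
\end{prop}

\begin{proof}
Let $\|\cdot\|$ be a norm with $\|f\|_\infty\le\|f\|\le C\|f\|_\infty$. All intervals are taken in $T_l$. A continuous function $f$ on $[0,x]$ is regarded as a member of $C_0(T_l)$ that vanishes elsewhere. For such $f$ and $y\ge x$, put $f^y=f+f(x)\chi_{(x,y]}$ and
\[
\mu(f,y)=\inf\bigl\{\|f^y+g\|: g\in C_0(T_l)\text{ vanishes outside }\{z:z>y\}\bigr\}.
\]
Then $\mu(f,y)$ is nondecreasing in $y$, and $|f(x)|\le\mu(f,y)\le C\|f\|_\infty$.

A \emph{stage} is a triple $p=(f,t,r)$, where $t\in\Lambda$, $\sup t<r\le1$, and $f:[0,t]\to[1,\infty)$ is continuous. We write
\[
V(p)=\{u\in\Lambda:u\ge t,\ \sup u<r\},\quad c(p)=f(t),\quad M(p)=\sup_{u\in V(p)}\mu(f,u).
\]
A stage $p'=(f',t',r')$ \emph{extends} $p$ if $t'\in V(p)$, $r'\le r$, $f'=f$ on $[0,t]$, and $c(p)\le f'\le c(p')$ on $[t,t']$. This relation is reflexive and transitive.

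Put $\theta_n=\frac12+2^{-n}$ for $n\ge1$. The quantity $J_n(p)=M(p)-\theta_nc(p)$ is nonnegative. Starting from $p_0'=(1,\emptyset,1)$, we construct stages $p_1,p_1',p_2,p_2',\dots$, each extending the previous one.

Given $p_{n-1}'$, choose an extension $p_n=(f_n,t_n,r_n)$ with $J_n(p_n)\le J_n(p'_{n-1})$, such that $J_n(p_n)$ is within $8^{-n}$ of the infimum of $J_n$ over all extensions of $p_{n-1}'$. Write $M_n=M(p_n)$ and $c_n=c(p_n)$. Then
\begin{equation}\label{min}
M(p)\ge M_n+\theta_n(c(p)-c_n)-8^{-n}\quad\text{for every $p$ extending $p_n$}.
\end{equation}
Pick $s\in V(p_n)$ with $s>t_n$, and let $g_n=f_n^s+2^{-n}\chi_{(t_n,s]}$, a function on $[0,s]$. Applying \eqref{min} to $(g_n,s,r_n)$, we find $s_n\in V(p_n)$ with $s_n\ge s$ and
\begin{equation}\label{up}
\mu(g_n,s_n)\ge M_n+2^{-n-1}-2\cdot8^{-n}.
\end{equation}
Now apply \eqref{min} to $(f_n^{s_n},s_n,r_n)$. After increasing $s_n$ within $V(p_n)$, which preserves \eqref{up}, we also have
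\begin{equation}\label{flat}
\mu(f_n,s_n)\ge M_n-2\cdot8^{-n}.
\end{equation}
Finally, let $p_n'=(f_n^{s_n},s_n,r_n')$ with $\sup s_n<r_n'<r_n$. Note that $M(p_n')\le M_n$ and $c(p'_n)=c_n$.

The inequality $J_{n+1}(p_{n+1})\le J_{n+1}(p'_n)$ and \eqref{min} give
\[
\theta_n(c_{n+1}-c_n)-8^{-n}\le M_{n+1}-M_n\le\theta_{n+1}(c_{n+1}-c_n).
\]
Hence $0\le c_{n+1}-c_n\le2\cdot4^{-n}$. So $c_n$ increases to a limit $c\ge1$, and $c-c_n\le3\cdot4^{-n}$.

Let $t=\bigcup_nt_n$ and $r=\lim_nr_n$. Then $\sup t\le r<r_n$ for every $n$, so $t\in\Lambda$. The functions $f_n^t$ converge uniformly to a continuous function $f$ on $[0,t]$, and
\[
f(t)=c,\qquad \|f-f_n^t\|_\infty\le3\cdot4^{-n},\qquad f=f_n^{s_n}\text{ on }[0,s_n].
\]
Put $x_0=(t,0)$ and $x_1=(t,1)$, so that $f^{x_0}=f$ and $f^{x_1}=f+c\chi_{\{x_1\}}$.

\medskip
\noindent\textbf{Claim.} \emph{$\|f^{x_i}\|\le M_n+4C\cdot4^{-n}$ for $i=0,1$ and every $n$.}

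\medskip
\noindent\emph{Proof of the Claim.} There are infinitely many $q\in Q\cap(r,r_n)$ with $l(q)=i$. For each of them, $u=t\cup\{q\}$ belongs to $V(p_n)$ and is an immediate successor of $x_i$ in $T_l$. We have
\[
\mu(f,u)\le\mu(f_n,u)+3C\cdot4^{-n}\le M_n+3C\cdot4^{-n}.
\]
So there is $h_u\in C_0(T_l)$, vanishing outside $\{z:z\ge u\}$, such that
\begin{equation}\label{hu}
h_u(u)=c,\qquad\|f^{x_i}+h_u\|\le M_n+4C\cdot4^{-n}.
\end{equation}
The functions $h_u$ are uniformly bounded and disjointly supported, so they form a weakly null sequence. The Claim follows from the weak lower semicontinuity of the norm.

\medskip
By \eqref{flat}, $\|f+g\|\ge M_n-2\cdot8^{-n}$ whenever $g$ vanishes outside $\{z:z>t\}$. Together with the Claim, this shows that $M_n\to\|f\|$ and that $\|f+g\|\ge\|f\|$ for all such $g$. We draw three conclusions.

First, the Claim gives $\|f^{x_1}\|\le\|f\|$. Hence the norm is constant on the segment joining $f$ and $f^{x_1}\ne f$, and it is not strictly convex.

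Second, choose distinct nodes $u_n$ and functions $h_{u_n}$ satisfying \eqref{hu} for $i=0$ and the index $n$. Then $f+h_{u_n}\to f$ weakly and $\|f+h_{u_n}\|\to\|f\|$, while $\|h_{u_n}\|\ge1$. So the norm is not Kadec.

Third, let $e_n=\chi_{(t_n,s_n]}$. This sequence is disjointly supported, hence weakly null. If the norm were Fr\'echet differentiable at $f$, we would have $\|f+2^{-n}e_n\|=\|f\|+o(2^{-n})$. But $f+2^{-n}e_n$ differs from $g_n^{s_n}$ only on $(s_n,t]$. So \eqref{up} and the Claim give
\[
\|f+2^{-n}e_n\|\ge\mu(g_n,s_n)\ge\|f\|+2^{-n-1}-4C\cdot4^{-n}-2\cdot8^{-n},
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Take $k$ as in Proposition \ref{good} and $l$ as in Proposition \ref{bad}. Let $K$ and $L$ be the one-point compactifications of $T_k$ and $T_l$. Then $C(K)\simeq C_0(T_k)$ and $C(L)\simeq C_0(T_l)$, and these spaces are Lipschitz isomorphic by Theorem \ref{same}.
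\end{proof}

\section{Lipschitz-free spaces}

Let $M$ be a metric space with a base point $0$. Let $\Lip_0(M)$ be the space of Lipschitz functions vanishing at $0$, normed by the Lipschitz constant. The \emph{Lipschitz-free space} $\cF(M)$ is the closed span of the evaluations $\delta_x$ in $\Lip_0(M)^*$, and the map $x\mapsto\delta_x$ is an isometry. Completing $M$ does not change $\cF(M)$.

We need the theory of supports due to Aliaga and Perneck\'a \cite{AP}, in the general form proved in \cite[Section 2]{APPP}.

\begin{theorem}\label{support}
Let $M$ be complete and let $\nu\in\cF(M)$. Let $\supp\nu$ be the set of all $x\in M$ such that every neighborhood of $x$ contains the support of some $f\in\Lip_0(M)$ with $\nu(f)\ne0$. Then $\nu$ lies in the closed span of $\{\delta_x:x\in\supp\nu\}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}(b)]
We may assume that $M$ is complete. By Stone's theorem, $M$ has a base $\bigcup_{n\ge1}\mathcal U_n$, where each $\mathcal U_n$ consists of pairwise disjoint nonempty open sets. For $U\in\mathcal U_n$ choose a point $x_U\in U$, and put $X_{n,U}=\R\delta_{x_U}$ and
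\[
p_{n,U}(\nu)=\tfrac1n\sup\bigl\{|\nu(f)|:f\in\Lip_0(M),\ \|f\|\le1,\ f=0\text{ outside }U\bigr\}.
\]
These are seminorms with $p_{n,U}\le\frac1n\|\cdot\|$. We check the two conditions of Lemma \ref{lur}.

If $\nu$ is a combination of $m$ evaluations, then for each $n$ at most $m$ of the numbers $p_{n,U}(\nu)$ are nonzero. So (i) holds for such $\nu$, and by density it holds for all $\nu$.

If $x\in\supp\nu$, then $p_{n,U}(\nu)\ne0$ whenever $x\in U\in\mathcal U_n$. Hence $x$ lies in the closure of $\{x_U:p_{n,U}(\nu)\ne0\}$, and (ii) follows from Theorem \ref{support}. Thus $\cF(M)$ has an equivalent LUR norm.

Now let $X$ be a Banach space. As in \cite{GK}, the barycenter map $\beta:\cF(X)\to X$, given by $\beta(\delta_x)=x$, is a quotient map with the Lipschitz section $x\mapsto\delta_x$. Proposition \ref{diag} gives $\cF(X)\sim X\oplus\ker\beta$.
\end{proof}

\begin{corollary}
Let $\mathcal P$ be an isomorphic property of Banach spaces that holds for all LUR spaces, passes to complemented subspaces, and fails for some space. Then $\mathcal P$ is not preserved by Lipschitz isomorphisms.
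\end{corollary}

\begin{proof}
If $X$ fails $\mathcal P$, then so does $X\oplus\ker\beta$, while $\cF(X)$ has $\mathcal P$.
\end{proof}

For instance, there is an LUR space that is Lipschitz isomorphic to a space containing $\ell_\infty$.

\section{Counting the spaces in one Lipschitz class}

For $Z\subseteq2^\omega$ of cardinality $\con$, let $\Psi_Z=2^{<\omega}\cup Z$ be the locally compact space of the almost disjoint family of branches determined by $Z$. The points of $2^{<\omega}$ are isolated. The basic neighborhoods of $x\in Z$ are obtained by removing finitely many isolated points from $U_x=\{x\}\cup\{x|n:n\in\omega\}$.

Restriction identifies $C_0(\Psi_Z)$ with a subspace $E_Z$ of $\ell_\infty(2^{<\omega})$. The characteristic function of the branch of $x\in2^\omega$ belongs to $E_Z$ exactly when $x\in Z$. So distinct sets $Z$ give distinct subspaces. These are spaces of the kind considered by Aharoni and Lindenstrauss \cite{AL}, and $E_Z\sim c_0(\con)$. Indeed, the restriction map $C_0(\Psi_Z)\to c_0(Z)$ has kernel $c_0$, and a Lipschitz section is given at $d\in2^{<\omega}$ by $\sup a^+(x)-\sup a^-(x)$, the suprema being taken over the $x\in Z$ that extend $d$.

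\begin{proof}[Proof of Theorem \ref{main}(c)]
Let $T$ be either of the trees $T_k$, $T_l$ used for part (a), and put $W_Z=C_0(T)\oplus E_Z$. By \eqref{absorb},
\[
W_Z\sim C_0(T)\oplus c_0(\con)\simeq C_0(T).
\]
If $T=T_l$, then $W_Z$ has no strictly convex, Kadec or Fr\'echet smooth norm, because its subspace $C_0(T_l)$ has none.

Suppose that $T=T_k$. The space $\Psi_Z$ satisfies the hypotheses of Corollary \ref{both}: take $U_d=\{d\}$ and $Sf(d,i)=2^{-|d|}f(d)$ for $d\in2^{<\omega}$, and $Sf(x,i)=f(x)$ for $x\in Z$. Those hypotheses pass to the disjoint union of $T_k$ and $\Psi_Z$. Hence $W_Z$ has an LUR norm and a $C^\infty$ norm.

We now count as in \cite[Theorem 5.1]{CCMPS}. Fix $Z_0$. The dual of $W_{Z_0}$ is isomorphic to $\ell_1(\con)$, so it has cardinality $\con$. An operator $W_{Z_0}\to\ell_\infty(2^{<\omega})$ is given by countably many functionals, so there are at most $\con$ such operators. If $W_Z\simeq W_{Z_0}$, then $E_Z$ is the range of one of them. Thus each isomorphism class contains $W_Z$ for at most $\con$ of the $2^\con$ sets $Z$, and there are $2^\con$ classes.
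\end{proof}

Our arguments leave two neighboring classes of norms undecided. The second of them also appears with a question mark in \cite{GLZ}.

\begin{prob}
Do Lipschitz isomorphisms preserve the existence of an equivalent G\^ateaux smooth norm? Do they preserve the existence of an equivalent weakly uniformly rotund norm?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AL} I. Aharoni and J. Lindenstrauss, \emph{Uniform equivalence between Banach spaces}, Bull. Amer. Math. Soc. 84 (1978), 281--283.

\bibitem{AP} R. J. Aliaga and E. Perneck\'a, \emph{Supports and extreme points in Lipschitz-free spaces}, Rev. Mat. Iberoam. 36 (2020), 2073--2089.

\bibitem{APPP} R. J. Aliaga, E. Perneck\'a, C. Petitjean and A. Proch\'azka, \emph{Supports in Lipschitz-free spaces and applications to extremal structure}, J. Math. Anal. Appl. 489 (2020), 124128.

\bibitem{CCMPS} F. Cabello S\'anchez, J. M. F. Castillo, W. Marciszewski, G. Plebanek and A. Salguero-Alarc\'on, \emph{Sailing over three problems of Koszmider}, J. Funct. Anal. 279 (2020), 108571.

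\bibitem{CM} J. M. F. Castillo and Y. Moreno, \emph{On the Lindenstrauss--Rosenthal theorem}, Israel J. Math. 140 (2004), 253--270.

\bibitem{DGZ90} R. Deville, G. Godefroy and V. Zizler, \emph{The three space problem for smooth partitions of unity and $C(K)$-spaces}, Math. Ann. 288 (1990), 613--625.

\bibitem{DGZ} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, Harlow, 1993.

\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003), 121--141.

\bibitem{GLZ} G. Godefroy, G. Lancien and V. Zizler, \emph{The non-linear geometry of Banach spaces after Nigel Kalton}, Rocky Mountain J. Math. 44 (2014), 1529--1583; arXiv:1207.2958.

\bibitem{H96} R. Haydon, \emph{Smooth functions and partitions of unity on certain Banach spaces}, Quart. J. Math. Oxford 47 (1996), 455--468.

\bibitem{H99} R. Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. 78 (1999), 541--584.

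\bibitem{MOTV} A. Molt\'o, J. Orihuela, S. Troyanski and M. Valdivia, \emph{A nonlinear transfer technique for renorming}, Lecture Notes in Math. 1951, Springer, 2009.

\bibitem{OAI} OpenAI, \emph{Lipschitz equivalent separable Banach spaces need not be linearly isomorphic}, preprint, 2026, github.com/openai/math.

\bibitem{Ta} R. Tanaka, \emph{Nonisomorphic separable Banach spaces at Lipschitz distance one}, arXiv:2611.06493.

\bibitem{Tr} S. Troyanski, \emph{On locally uniformly convex and differentiable norms in certain non-separable Banach spaces}, Studia Math. 37 (1971), 173--180.

\bibitem{Zi} V. Zizler, \emph{Locally uniformly rotund renorming and decompositions of Banach spaces}, Bull. Austral. Math. Soc. 29 (1984), 259--265.

\end{thebibliography}

\end{document}
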